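# List Decoding at Capacity over a Fixed Alphabet Cannot Be Local

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study list decoding from a fraction $p$ of worst-case errors over an alphabet of fixed size $q$. When the alphabet may grow as the gap to capacity shrinks, capacity is achievable with local list decoders [Hemenway, Ron-Zewi and Wootters, FOCS 2017], and with decoders using almost linear time and small space [Fathollahi, Ron-Zewi and Wootters, 2026].

We show that over a fixed alphabet neither is possible. For every $q$ and $p\in(0,1-1/q)$ there is $\gamma>0$ such that every code of length $n$ and rate at least $1-H_q(p)-\gamma$ has two properties. Any local list decoder with $Q$ queries and list size $L$ has $Q\log(2L)=\Omega(n)$. Any list decoder with time $T$ and space $S$ has $TS=\Omega(n^2)$. For binary codes at radius $1/2-\varepsilon$, the same bounds hold above rate $O(\varepsilon^3\sqrt{\log(1/\varepsilon)})$. The rate $\Omega(\varepsilon^3)$ of concatenated codes is therefore nearly optimal for such decoders, although capacity is $\Theta(\varepsilon^2)$.

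The proof uses a measure of overlap moments that resembles the entropic proxy of Alev et al. [SODA 2020]. When this measure is small, we construct two distant codewords that no low-degree test can distinguish from two independent draws from one list.

## 1 Introduction

A $q$-ary code can be list decoded from a fraction $p$ of errors, with short lists, at every rate below $1-H_q(p)$ and at no rate above it. We ask whether this capacity can be approached by decoders that see little of the received word at a time. One example is a *local* list decoder, which recovers any requested message symbol from a few queries and a short advice string. Such decoders underlie hardness amplification [STV01]. Another example is a global decoder that is fast and uses little memory.

Over large alphabets the answer is yes. Hemenway, Ron-Zewi and Wootters [HRW17] and Kopparty, Ron-Zewi, Saraf and Wootters [KRSW18] gave locally list decodable codes of rate $1-p-\tau$ with $n^{o(1)}$ queries. Fathollahi, Ron-Zewi and Wootters [FRW26] reached the same rate with a deterministic decoder using time $n^{1+\tau}$ and space $n^\tau$. In all of these constructions the alphabet grows as $\tau\to0$.

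Efficient list decoding at capacity over a *fixed* alphabet is a central open problem (see [KR26]). For binary codes at radius $1/2-\varepsilon$, concatenation preserves locality but gives rate $\Omega(\varepsilon^3)$ instead of $\Omega(\varepsilon^2)$. To our knowledge, nothing ruled out binary codes at capacity with, say, $n^{0.01}$ queries and constant list size.

**Our Results.** We settle the local and small-space versions of this problem in the negative, for every alphabet and radius.

**Theorem 1.1 (Decoding Near Capacity (Informal)).** *For every $q\ge2$ and $p\in(0,1-1/q)$ there is $\gamma>0$ such that every sufficiently long $q$-ary code of rate at least $1-H_q(p)-\gamma$ satisfies the following at radius $p$.*

- *[Queries] A local list decoder with $Q$ queries and list size $L$ has $Q\ln(2L)=\Omega(n)$.*
- *[Time and Space] A list decoder with time $T$ and space $S$ has $TS=\Omega(n^2)$.*

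The code may be nonlinear, and the decoders may be adaptive, randomized and nonuniform. The local decoder may also be quantum, and may err on a small constant fraction of the message. The gap $\gamma$ that we obtain is small. At high noise we determine the optimal rate almost exactly.

**Theorem 1.2 (Decoding from High Noise (Informal)).** *There is an absolute constant $K$ such that the following holds for all small $\varepsilon$. If a binary code with $k$ message bits has rate at least $K\varepsilon^3\sqrt{\ln(1/\varepsilon)}$, then decoding it at radius $1/2-\varepsilon$ requires*
$$Q\ln(2L)=\Omega\big(k/\ln^2(1/\varepsilon)\big)\qquad\text{and}\qquad TS=\Omega\big(k^2/\ln^4(1/\varepsilon)\big).$$
*For $\beta$-balanced codes with $\varepsilon^2\le\beta\le1/4$, the same holds at rate at least $K\varepsilon^2\beta\ln(1/\beta)$.*

Here $\varepsilon$ may depend on $n$. For fixed $\varepsilon$, known constructions reach rate $\Omega(\varepsilon^3)$ with $Q=O(n^{0.01})$ and $L=O(1)$ (Section 7.4), so the exponent $3$ is exact. The last part of the theorem applies to Ta-Shma's codes [TS17], which have rate $\beta^{2+o(1)}$. They cannot be locally list decoded with $\varepsilon\le\beta^{1/2+\Omega(1)}$, that is, substantially beyond the Johnson radius.

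**Remark 1.3.** We do not rule out polynomial-time decoding at capacity. We also do not know whether the factor $\sqrt{\ln(1/\varepsilon)}$ is necessary.

**Our techniques.** Alev, Jeronimo, Quintana, Srivastava and Tulsiani [AJQST20] list decode by minimizing an entropic proxy $\Psi$ over pseudo-distributions that agree with the received word. For a true distribution, $\Psi$ is the second moment of the inner product of two independent codewords. They show that a minimizer, although positive semidefinite only up to a bounded degree, must cover the list. Similar proxies appear in [KKK19, RY20].

Our entropic proxy resembles theirs. We bound higher moments of the same inner product, over a large set of codewords that agree with a common center. This yields a *pseudo-list*: a received word and two distinct nearby codewords whose joint law is positive semidefinite up to linear degree. Positivity forces a single advice string to cover both codewords, which a correct decoder cannot allow.

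**Related work.** Earlier query lower bounds do not distinguish rates near capacity from other constant rates. These include the roughly logarithmic bound of Katz and Trevisan [KT00], the bounds polynomial in $1/\varepsilon$ of [GSV18, RSV21, SV22], and the logarithmic bound of Dikstein et al. [DHIP26] for locally computable approximate codes. Gronemeier [Gro06] proved a time-space tradeoff for decoders that are deterministic and nonadaptive. Cook and Moshkovitz [CM26] relate time- and space-efficient decoding to locality.

Several ingredients are borrowed. Truncating a likelihood ratio by degree is the low-degree method of [HS17, KWB19]. Closest to Section 5 is the Franz–Parisi criterion of Bandeira et al. [BEHSWZ22], which compares this truncation with the removal of pairs of large overlap. Our time-space argument cuts a computation into segments as in Borodin and Cook [BC82], and reweights pairs as in the random-cluster model [FK72]. We also use Elias–Bassalygo averaging and Sidelnikov's observation that overlap moments are nonnegative [Sid74].

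## 2 Preliminaries

### 2.1 Codes and Decoders

Let $\Sigma=\mathbb Z_q$. A code is a map $\mathcal C:\Sigma^k\to\Sigma^n$ with $k\le n$, and its rate is $k/n$. Two words are *$p$-close* if their relative Hamming distance is at most $p$.

A set $M\subseteq\Sigma^k$ is *$(p,L)$-list decodable* if every word is $p$-close to $\mathcal C(x)$ for at most $L$ messages $x\in M$. It is *$\alpha$-separated* if its distinct elements have relative distance at least $\alpha$. For $\alpha\le 1-1/q$, the Gilbert–Varshamov argument gives an $\alpha$-separated set of size at least $q^{k(1-H_q(\alpha))}$.

**Definition 2.1 (Local List Decoder).** A *$(p,\eta,L,Q)$-local list decoder* is a distribution over tuples $(A_1,\dots,A_L)$ of randomized or quantum algorithms, each making at most $Q\ge1$ queries. Whenever $y$ is $p$-close to $\mathcal C(x)$, with probability at least $1/2$ over the tuple, some $a\in[L]$ must satisfy
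$$\Pr_{j\in[k],\,A_a}\big[A_a^y(j)\ne x_j\big]\le\eta .$$

The standard definition (see [RSV21]) asks for success probability $2/3$ at every $j$. It implies ours for every $\eta>0$, after $O(\log(1/\eta))$ repetitions.

**Definition 2.2 (Time and Space).** A *program* runs for $T$ steps with $S\ge\log_2n$ bits of memory. In each step it reads one symbol of $y$, updates its memory, and may append one symbol to a write-only output. These actions may depend arbitrarily on the step number and the memory, and the last two may also depend on the symbol read. The output is parsed as a sequence of messages.

A *$(p,T,S)$-list decoder* is a distribution over programs such that, whenever $y$ is $p$-close to $\mathcal C(x)$, the output contains $x$ with probability at least $2/3$.

### 2.2 Low-Degree Functions

A function on $\Sigma^n$ has *degree at most $D$* if it is a sum of functions of at most $D$ coordinates each. The acceptance probability of a $Q$-query randomized or quantum algorithm has degree at most $2Q$ [BBCMW01].

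Let $\nu=\nu_1\times\dots\times\nu_n$ be a product measure of full support, and write $\langle f,g\rangle_\nu=\mathbb E_\nu[fg]$. Let $E_i$ average over coordinate $i$. We use the orthogonal Efron–Stein decomposition [OD14, Chapter 8]:
$$f=\sum_{U\subseteq[n]}f^U,\qquad f^U=\prod_{i\in U}(I-E_i)\prod_{i\notin U}E_i\,f,\qquad f^{=s}=\sum_{|U|=s}f^U .$$
The function $f^U$ depends only on the coordinates in $U$, satisfies $\|f^U\|_\infty\le2^{|U|}\|f\|_\infty$, and vanishes if $|U|$ exceeds the degree of $f$. For $z\in\mathbb C$, the operator $\mathsf T_z=\prod_i(zI+(1-z)E_i)$ multiplies $f^{=s}$ by $z^s$.

## 3 Proof Strategy and Organization

Suppose $X,X'$ are independent draws from the list of a word $Y$. Then $\mathbb E[h_X(Y)h_{X'}(Y)]\ge0$ for every family of functions $(h_x)$. If the list is short, much of this expectation comes from the event $X=X'$. We want to remove that event and keep the inequality for low-degree functions.

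**Definition 3.1 (Pseudo-List).** Let $D\ge1$ be an integer. A *pseudo-list* of radius $p$ and order $D$ on $M\subseteq\Sigma^k$ is a random triple $(X,X',Y)\in M\times M\times\Sigma^n$, with law symmetric in $X$ and $X'$, satisfying the following.

- [Distinctness] $X\ne X'$ always.
- [Agreement] Conditioned on any value of $(X,X')$, the word $Y$ is $p$-close to $\mathcal C(X)$ with probability at least $1/2$.
- [Positivity] For every family of functions $h_x:\Sigma^n\to[-1,1]$ of degree at most $D$,
$$\mathbb E[h_X(Y)h_{X'}(Y)]\ge-e^{-D}.$$

**Lower bounds.** Let $h_x(y)$ test whether a fixed advice string decodes $y$ to $x$. Some advice string passes this test for $X$ with probability $\Omega(1/L)$. By positivity it passes for both $X$ and $X'$ with probability $\Omega(1/L^2)$. This is impossible when the two messages are far apart.

**Constructing pseudo-lists.** Send a random message through a noisy channel and draw $X'$ from the posterior. This law is exactly positive, but it is dominated by $X=X'$. We show that removing the pairs of large overlap has almost the same effect as truncating by degree, and truncation preserves positivity. The entropic proxy controls the difference between the two operations.

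**Bounding the proxy.** List decodability itself limits overlaps. If many codewords correlate with a given one, then moving the center toward that codeword produces a long list. Near capacity, this makes large overlaps rare at a strictly faster exponential rate than the posterior favors them. At high noise, the channel weights a pair of codewords $c,c'$ by about $\exp(O(\varepsilon^2)\langle c,c'\rangle)$, while typically $|\langle c,c'\rangle|=O(\varepsilon n)$. Truncation at degree $O(\varepsilon^3n)$ then suffices, which explains the exponent $3$.

### Organization of Results

Section 4 derives both lower bounds from a pseudo-list. Section 5 gives an abstract framework for constructing pseudo-lists. We instantiate it near capacity in Section 6 and at high noise in Section 7.

## 4 Pseudo-Lists and Limits on Decoding

We first note that a long list is already a pseudo-list.

**Claim 4.1.** *If $M$ is not $(p,2e^D)$-list decodable, then it has a pseudo-list of radius $p$ and order $D$.*

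*Proof.* Fix a word $Y$ whose list has size $N>2e^D$. Let $(X,X')$ be a uniform pair of distinct elements of this list. Then
$$\mathbb E[h_Xh_{X'}]=\frac{(\sum_xh_x)^2-\sum_xh_x^2}{N(N-1)}\ge-\frac1{N-1}\ge-e^{-D}.\qquad\blacksquare$$

Suppose a symmetric law satisfies positivity with error $\xi$ in place of $e^{-D}$. If the $h_x$ have degree at most $D$ and values in $[0,1]$, then applying positivity to $h_x-\mathbb E[h_X(Y)]$ gives the *covering inequality*
$$\mathbb E[h_X(Y)h_{X'}(Y)]\ \ge\ \big(\mathbb E[h_X(Y)]\big)^2-\xi .\tag{1}$$

### 4.1 Local Decoders

**Lemma 4.2 (Queries).** *Suppose an $8\eta$-separated set $M$ has a pseudo-list of radius $p$ and order $D$. Then every $(p,\eta,L,Q)$-local list decoder has $Q\ln(2L)=\Omega(\eta D)$.*

*Proof.* Let $m=\lceil(2/\eta)\ln(200L^2)\rceil$. We assume $2Qm\le D$ and derive a contradiction.

Fix a tuple and an index $a$. Run $A_a^y$ independently on $m$ uniform positions, and let $h_x(y)$ be the probability that at most $2\eta m$ answers disagree with $x$. This function has degree at most $D$. Write $\mathrm{err}_x(y)=\Pr_{j,A_a}[A_a^y(j)\ne x_j]$.

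If $\mathrm{err}_x(y)\le\eta$, then $h_x(y)\ge1/2$ by Markov's inequality. If $\mathrm{err}_x(y)\ge4\eta$, then $h_x(y)\le e^{-\eta m/2}$ by the Chernoff bound. Distinct $x,x'\in M$ have $\mathrm{err}_x(y)+\mathrm{err}_{x'}(y)\ge8\eta$. Hence for every $y$,
$$h_x(y)h_{x'}(y)\le\frac1{200L^2}.$$

By agreement and Definition 2.1, the average over tuples of $\sum_a\mathbb E[h_X(Y)]$ is at least $1/8$. So some tuple and index have $\mathbb E[h_X(Y)]\ge1/(8L)$. Since $e^{-D}\le1/(200L^2)$, inequality (1) gives
$$\frac1{200L^2}\ge\frac1{64L^2}-\frac1{200L^2},$$
which is false. $\blacksquare$

### 4.2 Decoders with Bounded Time and Space

A small-space decoder prints each block of the message using few queries, with its memory serving as advice. This advice changes from block to block, so (1) only shows that $X$ and $X'$ agree on a block with exponentially small probability. We amplify this probability by a reweighting that preserves positivity.

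**Lemma 4.3 (Time and Space).** *Suppose an $8\eta$-separated set $M$ has a pseudo-list of radius $p$ and order $D\le k$. Then every $(p,T,S)$-list decoder has $TS=\Omega_\eta(D^2)$.*

*Proof.* Assume $TS\le cD^2$ for a sufficiently small $c=c(\eta)$. The decoder prints a message, so $T\ge k\ge D$. A *configuration* is a step number together with a memory state. There are $N=T2^S\le2^{3S}$ configurations. Set
$$r=\lceil T/(\eta D)\rceil,\qquad w=(N/\eta)^2 .$$
Then $r\le k$ and $r\ln(1+w)=O_\eta(TS/D)\le D/4$. In particular,
$$(1+w)^re^{-D}\le1/2.\tag{2}$$

Partition $[k]$ into $r$ nonempty intervals, called blocks, of length at most $2k/r$. Distinct elements of $M$ differ on at least $4\eta r$ blocks. Let $\Pr_*$ be the law of the pseudo-list reweighted by
$$\prod_B\big(1+w\,\mathbf 1[X_B=X'_B]\big).$$
Let $\Pr_B$ be the law reweighted by the same product without the factor for $B$. These laws are symmetric. They retain distinctness and agreement, because the weights do not depend on $Y$.

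*Positivity of $\Pr_B$.* Independently for each block $B'\ne B$, choose a function $s_{B'}$ as follows. With probability $w/(1+w)$ it is a uniformly random $\pm1$-valued function of $x_{B'}$, and otherwise it is the constant $1$. Let $s=\prod_{B'\neq B}s_{B'}$. The weight defining $\Pr_B$ equals
$$(1+w)^{r-1}\,\mathbb E_s[s(X)s(X')],$$
and its normalizing constant is at least $1$. Apply positivity to the families $(s(x)h_x)$ and average over $s$. This shows that $\Pr_B$ satisfies positivity with error $\xi=(1+w)^{r-1}e^{-D}$. By (2), $w\xi\le1/2$.

*Quickly printed blocks.* Draw the program independently of the triple. Let $\mathcal F_B$ be the event that the program prints $X$ on input $Y$, and that block $B$ of the first printed copy is produced within $D$ consecutive steps. Put $g=\Pr_B[\mathcal F_B]$.

For a program and a configuration, let $h_x(y)$ indicate that the next $D$ steps from this configuration print a string beginning with $x_B$. This function has degree at most $D$, and $h_xh_{x'}\le\mathbf 1[x_B=x'_B]$. Some program and configuration have $\mathbb E_B[h_X(Y)]\ge g/N$. By (1),
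$$\Pr\nolimits_B[X_B=X'_B]\ge g^2/N^2-\xi .$$
Restoring the factor for $B$ and using the AM–GM inequality gives
$$\Pr\nolimits_*[\mathcal F_B\text{ and }X_B\ne X'_B]\le\frac g{1+w\Pr_B[X_B=X'_B]}\le\frac g{1/2+wg^2/N^2}\le\frac N{\sqrt{2w}}=\frac\eta{\sqrt2}.$$

On the other hand, under $\Pr_*$ the program prints $X$ with probability at least $1/3$. When it does, at most $T/D\le\eta r$ blocks take more than $D$ steps. At least $3\eta r$ blocks then satisfy both $\mathcal F_B$ and $X_B\ne X'_B$. Summing over blocks gives $\eta r\le\eta r/\sqrt2$, a contradiction. $\blacksquare$

## 5 Abstract Framework for Pseudo-Lists

### 5.1 Entropic Proxy

Fix a set $M$ of messages and a product measure $\nu$ of full support on $\Sigma^n$. A *channel* assigns to each $x\in M$ a product distribution on $\Sigma^n$. We write its density with respect to $\nu$ as
$$\Lambda_x(y)=\prod_i\big(1+v_{x,i}(y_i)\big),\qquad\mathbb E_{\nu_i}[v_{x,i}]=0,\qquad v_{x,i}\ge-1 .$$
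The channel has *strength* $\kappa$ if $\mathbb E_{\nu_i}[v_{x,i}^2]\le\kappa$ for all $x$ and $i$. We always assume $\kappa\le1/2$.

For a pair $(x,x')$, put $u_i=\mathbb E_{\nu_i}[v_{x,i}v_{x',i}]$, so that $|u_i|\le\kappa$. The *overlap* of the pair is $u=\sum_iu_i$. The pair also defines a product distribution
$$\pi_{xx'}(y)=\frac{\nu(y)\Lambda_x(y)\Lambda_{x'}(y)}{\prod_i(1+u_i)} .$$
Call the pair *confusable* if $x\ne x'$ and, for each of $\mathcal C(x)$ and $\mathcal C(x')$, a sample from $\pi_{xx'}$ is $p$-close to it with probability at least $1/2$. In probabilities and expectations below, $x$ and $x'$ are independent and uniform in $M$.

**Definition 5.1 (Entropic Proxy).** For $\lambda>1$ and $t\in\mathbb N$, let
$$\Psi_{\lambda,t}=\max_{0\le m\le t}\ \frac{\lambda^m}{m!}\,\mathbb E_{x,x'}|u|^m .$$

For the binary symmetric channel with uniform $\nu$, the term $m=2$ is the proxy of [AJQST20] up to scaling. The term $m=0$ shows that $\Psi_{\lambda,t}\ge1$.

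**Theorem 5.2 (Pseudo-List Theorem).** *Let $1\le D\le n$ and $b\ge1$ be integers, and let $\lambda\in(1,2]$. Suppose a channel of strength $\kappa$ satisfies*

1. *$\Pr[(x,x')\text{ is not confusable}]\le e^{-2b}$, and*
2. *$b\ln\lambda\ \ge\ \ln\Psi_{\lambda,4b}+2\kappa^2n+3D\ln(90n/D)+3\ln(10b)$.*

*Then $M$ has a pseudo-list of radius $p$ and order $D$.*

### 5.2 Truncation by Degree

Given functions $h_x:\Sigma^n\to[-1,1]$ of degree at most $D$, define the polynomial
$$F_{xx'}(z)=\big\langle h_x\Lambda_x,\ \mathsf T_z(h_{x'}\Lambda_{x'})\big\rangle_\nu=\sum_sF^{(s)}_{xx'}z^s .$$
Its coefficients are nonnegative on average:
$$\mathbb E_{x,x'}F^{(s)}_{xx'}=\big\|(\mathbb E_x\,h_x\Lambda_x)^{=s}\big\|_\nu^2\ge0.\tag{3}$$

**Lemma 5.3 (Growth).** *Let $A=(90n/D)^{2D}e^{2\kappa^2n}$. For $|z|\le2$ we have $|F_{xx'}(z)|\le Ae^{|z||u|}$. Consequently, for $0<r\le2$,*
$$|F^{(s)}_{xx'}|\le A\,r^{-s}e^{r|u|}.\tag{4}$$

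*Proof.* Expand $h_x$ and $h_{x'}$ in the Efron–Stein decomposition. This gives at most $(en/D)^{2D}$ terms. Consider one term, and let $U$ be the union of its two index sets, so that $|U|\le2D$. The term is an inner product over the coordinates in $U$, multiplied by $\prod_{i\notin U}(1+zu_i)$.

The two components of $h$ are bounded by $2^D$ and the densities are nonnegative. The inner product therefore has absolute value at most
$$4^D\prod_{i\in U}\big(|z|(1+u_i)+|1-z|\big)\le4^D6^{2D}.$$
Also $|1+zu_i|^2\le\exp(2\,\mathrm{Re}(z)u_i+|z|^2u_i^2)$, so
$$\prod_{i\notin U}|1+zu_i|\le\exp\big(|z|(|u|+2D\kappa)+2\kappa^2n\big)\le\exp\big(|z||u|+2D+2\kappa^2n\big).$$
The first claim follows because $144e^4\le90^2$. Cauchy's estimate on the circle $|z|=r$ gives (4). $\blacksquare$

### 5.3 Proof of the Pseudo-List Theorem

Call a pair *good* if it is confusable and $|u|\le b$. Put $t=4b$ and $\Psi=\Psi_{\lambda,t}$. We compare
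$$\mathcal B(h)=\mathbb E_{x,x'}\big[\mathbf 1_{\rm good}\,F_{xx'}(1)\big]\qquad\text{with}\qquad\mathcal T(h)=\mathbb E_{x,x'}\sum_{s\le t}F^{(s)}_{xx'} .$$
Three kinds of pairs contribute to the difference.

*Good pairs.* These contribute their coefficients with $s>t$. By (4) with $r=2$, the total is at most $Ae^{2b}2^{-4b}\le A\lambda^{-b}$.

*Other pairs with $|u|\le b$.* These have probability at most $e^{-2b}$ and contribute $t+1\le5b$ coefficients each. By (4) with $r=1$, the total is at most $5bAe^{-b}\le5bA\lambda^{-b}$.

*Pairs with $|u|>b$.* Let $m=\min(t,\lfloor|u|\rfloor)$, so that $b\le m\le t$. For $s\le t$, inequality (4) with $r=\min(1,t/|u|)$ gives
$$|F^{(s)}_{xx'}|\le eA\,(e|u|/m)^m .$$
For each fixed $m\in[b,t]$, the bound $m!\le e\sqrt m\,(m/e)^m$ gives
$$\mathbb E\,(e|u|/m)^m\le e\sqrt t\,\Psi\lambda^{-b}.$$
There are at most $t$ values of $m$ and $5b$ values of $s$. The total is at most $5b\,e^2t^{3/2}A\Psi\lambda^{-b}$.

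Adding the three bounds and using hypothesis 2,
$$|\mathcal B(h)-\mathcal T(h)|\le500\,b^3A\Psi\lambda^{-b}\le e^{-D}/2 .$$
By (3), $\mathcal T(h)\ge0$, so $\mathcal B(h)\ge-e^{-D}/2$. For the constant family $h_x=1$, the term $s=0$ gives $\mathcal T(1)\ge1$, so $\mathcal B(1)\ge1/2$.

Now sample a good pair $(X,X')$ with probability proportional to $\prod_i(1+u_i)$, and then sample $Y\sim\pi_{XX'}$. Symmetry, distinctness and agreement hold by the definition of a good pair. Positivity holds because
$$\mathbb E[h_X(Y)h_{X'}(Y)]=\mathcal B(h)/\mathcal B(1)\ge-e^{-D}.\qquad\blacksquare$$

## 6 Instantiation I: Codes Near Capacity

This section proves the formal version of Theorem 1.1.

**Theorem 6.1 (Decoding Near Capacity).** *For every $q\ge2$ and $p\in(0,1-1/q)$ there is $\gamma>0$ such that the following holds for all large $n$ and every $q$-ary code of rate at least $1-H_q(p)-\gamma$.*

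- *[Queries] Every $(p,\gamma,L,Q)$-local list decoder has $Q\ln(2L)\ge\gamma n$.*
- *[Time and Space] Every $(p,T,S)$-list decoder has $TS\ge\gamma n^2$.*

Write
$$\mathcal H(s)=H_q(s)\ln q,\qquad\theta=\mathcal H'(p)=\ln\frac{(q-1)(1-p)}p>0,\qquad\zeta=e^{-\theta}.$$
Implicit constants in this section depend only on $p$ and $q$. We take $\delta>0$ sufficiently small in terms of $p$ and $q$, and then $n$ sufficiently large.

**Lemma 6.2.** *If $\ln|M_0|\ge(\ln q-\mathcal H(p)-\delta^2)n$, then $M_0$ has a pseudo-list of radius $p$ and order $D=\lfloor\delta^3n\rfloor$.*

We prove the lemma in the next three subsections. By Claim 4.1, we may assume that $M_0$ is $(p,2e^D)$-list decodable.

### 6.1 The Center and the Channel

Change $\delta$ by $O(1/n)$ so that $(p+\delta)n/(q-1)$ is an integer. Let $P$ be the distribution on $\Sigma$ with $P(0)=1-p-\delta$ that is uniform on the nonzero symbols.

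There are $\exp(n\mathcal H(p+\delta)-O(\ln n))$ words with empirical distribution $P$. Averaging over centers, there is a word $y_0$ for which the set
$$M=\{x\in M_0:\ \mathcal C(x)-y_0\text{ has empirical distribution }P\}$$
satisfies
$$\ln|M|\ge\theta\delta n-O(\delta^2n).\tag{5}$$
Translation preserves distances and degrees, so assume $y_0=0$.

The channel will move the center slightly toward the codeword. For $\sigma\ne0$, put $P_\sigma(a)=P(a-\sigma)$ and $f_\sigma=P_\sigma/P$. Let $\omega=P(0)-P(\sigma)=\Theta(1)$. Then
$$P_\sigma-P=\omega(\mathbf 1_\sigma-\mathbf 1_0),\qquad P_\sigma\ge\zeta P.\tag{6}$$
Define $\tau=\Theta(\delta)$ by
$$(q-1)\tau\omega=(1+\zeta/2)\delta .$$
Each $\nu_i$ gives mass $\tau$ to every nonzero symbol. If $\mathcal C(x)_i=a$, the channel outputs each $\sigma\ne0$ at coordinate $i$ with probability $\tau f_\sigma(a)$, and otherwise outputs $0$. Thus $v_{x,i}(\sigma)=f_\sigma(a)-1$ and $v_{x,i}(0)=O(\tau)$. The strength is $\kappa=O(\delta)$.

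Write the joint empirical distribution of $(\mathcal C(x),\mathcal C(x'))$ as $P(a)P(a')(1+g(a,a'))$. The function $g$ has mean zero under $P$ in each argument. Define
$$d_\sigma(a)=g(a,\sigma)-g(a,0),\qquad G=\max_{a,\ \sigma\ne0}d_\sigma(a).$$
Since $\mathbb E_P[d_\sigma]=0$, we have $G\ge0$.

**Claim 6.3.** *Every pair satisfies the following.*

1. *$\|g\|_\infty=O(G)$.*
2. *$u\le(1-\zeta/2)\,\delta nG+O(\delta^2n)$.*
3. *The expected relative distance from $Y\sim\pi_{xx'}$ to each of $\mathcal C(x)$ and $\mathcal C(x')$ is $p-\zeta\delta/2+O(\delta G+\delta^2)$.*

*Proof.* The function $d_\sigma$ has mean zero and is at most $G$, so $|d_\sigma|\le G/\min_aP(a)$. Hence each $g(a,\cdot)$ has mean zero and oscillation $O(G)$. This proves part 1.

Averaging $u_i$ over the joint empirical distribution and using (6),
$$\begin{aligned}\frac un&=\tau\sum_{\sigma\ne0}\sum_{a,a'}(P_\sigma-P)(a)\,(P_\sigma-P)(a')\,(1+g(a,a'))+O(\tau^2)\\&=\tau\omega\sum_{\sigma\ne0}\mathbb E_{P_\sigma}[d_\sigma]+O(\tau^2).\end{aligned}$$
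The measure $P_\sigma-\zeta P$ is nonnegative and has mass $1-\zeta$. Since $\mathbb E_P[d_\sigma]=0$, it follows that $\mathbb E_{P_\sigma}[d_\sigma]\le(1-\zeta)G$. Part 2 follows from $(1+\zeta/2)(1-\zeta)\le1-\zeta/2$.

At a coordinate with symbols $(a,a')$, we have $\Pr[Y_i=\sigma]=\tau f_\sigma(a)f_\sigma(a')+O(\tau^2)$. Changing this coordinate from $0$ to $\sigma$ lowers the number of disagreements with $\mathcal C(x)$ by $\mathbf 1[a=\sigma]-\mathbf 1[a=0]$. The expected relative distance therefore falls from $p+\delta$ by
$$\tau\sum_{\sigma\ne0}\big(P_\sigma(\sigma)-P_\sigma(0)\big)+O(\tau\|g\|_\infty+\tau^2)=(1+\zeta/2)\delta+O(\delta G+\delta^2).$$
The same calculation applies to $x'$. $\blacksquare$

### 6.2 List Decodability Makes Large Overlaps Rare

The next bound has coefficient $1-\zeta/4$, while Claim 6.3 has coefficient $1-\zeta/2$. This margin allows $\lambda>1$ in the proxy.

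**Lemma 6.4 (Tail Bound).** *There is $s_0=s_0(p,q)>0$ such that for all $s\in[0,s_0]$,*
$$\Pr[G\ge s]\le\exp\big(-(1-\zeta/4)\,\delta ns+O(\delta^2n)\big).$$

*Proof.* Fix $x$ and a joint empirical distribution with $G\ge s$. Let $(a,\sigma)$ attain the maximum defining $G$, and let $J=\{i:\mathcal C(x)_i=a\}$. For every $x'$ with this joint distribution, the numbers of occurrences of $\sigma$ and of $0$ in $\mathcal C(x')|_J$ are
$$N_\sigma=nP(a)P(\sigma)(1+g(a,0)+G),\qquad N_0=nP(a)P(0)(1+g(a,0)).$$

Write $\|g\|_\infty\le C_0G$ with $C_0=O(1)$. Then $1+g(a,\sigma)\ge\max(G,1-C_0G)=\Omega(1)$, so $N_\sigma=\Theta(n)$. Moreover, $P(0)/P(\sigma)\le e^\theta$, so
$$\frac{N_0}{N_\sigma}\le e^\theta\,\frac{1+C_0G}{1+C_0G+G}\le e^\theta\,\frac{1+C_0s}{1+C_0s+s}\le e^{\theta'},\qquad\text{where }\theta'=\theta-(1-\zeta/4)s .$$
The last inequality holds if $s_0$ is small enough. We also require $s_0\le\theta/2$, so that $\theta'\ge\theta/2$.

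Put $\mu=\delta n/(e^{\theta'}-1)$ and $r=\mu/N_\sigma=O(\delta)$. Form a random word $y$ by setting each coordinate of $J$ to $\sigma$ independently with probability $r$, and all remaining coordinates to $0$. Its number of disagreements with $\mathcal C(x')$ is $(p+\delta)n-Z_\sigma+Z_0$, where $Z_\sigma\sim\mathrm{Bin}(N_\sigma,r)$ and $Z_0\sim\mathrm{Bin}(N_0,r)$ are independent. So $y$ is $p$-close to $\mathcal C(x')$ whenever $Z_\sigma=\lceil e^{\theta'}\mu\rceil$ and $Z_0\le\mu$.

The variable $Z_0$ is stochastically dominated by $\mathrm{Bin}(\lceil e^{\theta'}N_\sigma\rceil,r)$. Fact A.1 gives
$$\begin{aligned}\ln\Pr[Z_\sigma=\lceil e^{\theta'}\mu\rceil]&\ge\mu\,(e^{\theta'}-1-\theta'e^{\theta'})-O(\delta^2n),\\ \ln\Pr[Z_0\le\mu]&\ge\mu\,(\theta'+1-e^{\theta'})-O(\delta^2n).\end{aligned}$$
The right-hand sides sum to $-\theta'\delta n-O(\delta^2n)$.

Every $y$ is $p$-close to at most $2e^D$ codewords from $M$. Hence at most $\exp(\theta'\delta n+O(\delta^2n))$ messages $x'$ have this joint distribution with $x$. Sum over the $n^{O(1)}$ joint distributions and divide by $|M|$, using (5). $\blacksquare$

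### 6.3 Bounding the Proxy

*Proof of Lemma 6.2.* We apply Theorem 5.2 with $\lambda=1+\zeta/4$ and $b=\lceil\delta^{3/2}n\rceil$.

Decrease $s_0$ so that, for $G\le s_0$, the expected distances in Claim 6.3 are at most $p-\zeta\delta/4$. By Chebyshev's inequality, every pair with $x\ne x'$ and $G\le s_0$ is confusable. By (5) and Lemma 6.4, the remaining pairs have probability $e^{-\Omega(\delta n)}\le e^{-2b}$. This is hypothesis 1.

Let $u_+=\max(u,0)$ and $\alpha=(1-\zeta/4)\delta n$. Claim 6.3 gives $\lambda u_+\le\alpha G+O(\delta^2n)$. By Lemma 6.4,
$$\mathbb E\big[e^{\lambda u_+}\mathbf 1_{G\le s_0}\big]\le e^{O(\delta^2n)}\Big(1+\int_0^{s_0}\alpha e^{\alpha s}\Pr[G\ge s]\,ds\Big)\le e^{O(\delta^2n)} .$$
All pairs have $|u|\le\kappa n=O(\delta n)$. Hence for $m\le4b$,
$$\frac{(\lambda u_+)^m}{m!}\le\delta^{-m}e^{\delta\lambda u_+}\le\exp\big(O(\delta^{3/2}\ln(1/\delta)\,n)\big).$$
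The product of this bound with $\Pr[G>s_0]\le e^{-\Omega(\delta n)}$ is at most $1$. Combining the two ranges of $G$,
$$\frac{\lambda^m}{m!}\,\mathbb E[u_+^m]\le e^{O(\delta^2n)}\qquad\text{for all }m\le4b .$$

It remains to handle negative overlaps. The overlap is an inner product $\langle v_x,v_{x'}\rangle$ in $\bigoplus_iL^2(\nu_i)$, so $\mathbb E[u^m]=\|\mathbb E_xv_x^{\otimes m}\|^2\ge0$. For odd $m$ this gives $\mathbb E|u|^m\le2\,\mathbb E[u_+^m]$. For even $m\ge2$, use $\mathbb E|u|^m\le n\,\mathbb E|u|^{m-1}$. We conclude that $\ln\Psi_{\lambda,4b}=O(\delta^2n)$.

The other terms on the right of hypothesis 2 are also $O(\delta^2n)$, while its left side is $\Omega(\delta^{3/2}n)$. So it holds for small $\delta$. $\blacksquare$

*Proof of Theorem 6.1.* Fix $\delta$ as in Lemma 6.2, small enough that $D\le k$. Choose $\eta>0$ with $(\eta+H_q(8\eta))\ln q\le\delta^2$. If the rate is at least $1-H_q(p)-\eta$, the Gilbert–Varshamov argument gives an $8\eta$-separated set $M_0$ satisfying the hypothesis of Lemma 6.2. Lemmas 4.2 and 4.3 then give both conclusions for a sufficiently small $\gamma\le\eta$. $\blacksquare$

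## 7 Instantiation II: Binary Codes at High Noise

We write codewords as $c_x\in\{\pm1\}^n$ and use the standard inner product. Thus $y$ is $(1/2-\varepsilon)$-close to $c_x$ exactly when $\langle y,c_x\rangle\ge2\varepsilon n$. The code is *$\beta$-balanced* if $|\langle c_x,c_{x'}\rangle|\le\beta n$ for all $x\ne x'$. Put $\ell=\ln(1/\varepsilon)$. Implicit constants in this section are absolute.

**Theorem 7.1 (Decoding from High Noise).** *There are constants $K,\varepsilon_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Suppose a binary code either*

- *(i) has rate at least $3K\varepsilon^3\sqrt\ell$, or*
- *(ii) is $\beta$-balanced for some $\beta\in[\varepsilon^2,1/4]$ and has rate at least $3K\varepsilon^2\beta\ln(1/\beta)$.*

*Then every $(1/2-\varepsilon,1/100,L,Q)$-local list decoder has $Q\ln(2L)=\Omega(k/\ell^2)$. Every $(1/2-\varepsilon,T,S)$-list decoder has $TS=\Omega(k^2/\ell^4)$.*

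Choose a $0.08$-separated set $M_0$ with $H:=\ln|M_0|\ge k/3$, and put $D=\lfloor H/(K\ell^2)\rfloor$. If $D=0$, the conclusions are trivial. Otherwise, by Lemmas 4.2 and 4.3, it suffices to construct a pseudo-list of order $D$ on $M_0$. By Claim 4.1, we may assume that $M_0$ is $(1/2-\varepsilon,2e^D)$-list decodable. In the estimates below, implicit constants do not depend on $K$.

### 7.1 The Channel

First, $\varepsilon^2n\ge2$. Otherwise a uniform $y$ would satisfy $\langle y,c_x\rangle\ge\min(n,3\sqrt n)\ge2\varepsilon n$ with probability $\Omega(1)$. This would give $e^H=O(e^D)$, contradicting $H\ge KD$.

Chebyshev's inequality now shows that any $Y\in\{\pm1\}^n$ with independent coordinates satisfies
$$\mathbb E\langle Y,c_x\rangle\ge3\varepsilon n\quad\Longrightarrow\quad\Pr[\langle Y,c_x\rangle\ge2\varepsilon n]\ge1/2.\tag{7}$$

Let $\nu$ be uniform. Given vectors $d_x\in[-2,2]^n$, to be chosen later, we use the channel $v_{x,i}(y_i)=8\varepsilon\,d_{x,i}\,y_i$. It has strength $\kappa=256\varepsilon^2$ and overlap $u=64\varepsilon^2\langle d_x,d_{x'}\rangle$. Under $\pi_{xx'}$,
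$$\mathbb E[Y_i]=\frac{8\varepsilon(d_{x,i}+d_{x',i})}{1+64\varepsilon^2d_{x,i}d_{x',i}}=8\varepsilon(d_{x,i}+d_{x',i})+O(\varepsilon^3).$$
By (7), a pair with $x\ne x'$ is confusable provided that
$$\langle d_x+d_{x'},c_x\rangle\ge0.4n\qquad\text{and}\qquad\langle d_x+d_{x'},c_{x'}\rangle\ge0.4n.\tag{8}$$

In both cases of the theorem, $H\ge K\varepsilon^4n$. Since $D\ln(90n/D)$ is increasing for $D\le n$,
$$D\ln(90n/D)\le\frac H{K\ell^2}\ln\frac{90\ell^2}{\varepsilon^4}=O\Big(\frac H{K\ell}\Big).\tag{9}$$

### 7.2 Instantiation to Balanced Codes

*Proof of Theorem 7.1(ii).* Take $M=M_0$, $d_x=c_x$, $\lambda=2$ and $b=\lfloor H/(4\ln(1/\beta))\rfloor$. Then $b=\Omega(H/\ell)=\Omega(K)$.

All pairs with $x\ne x'$ satisfy (8). The other pairs have probability $e^{-H}\le e^{-2b}$, so hypothesis 1 of Theorem 5.2 holds.

For $m\le4b$ we have $\beta^{-m}\le e^H$. Separating the pairs with $x=x'$,
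$$\frac{2^m}{m!}\,\mathbb E|u|^m\le\frac{(128\varepsilon^2\beta n)^m}{m!}\big(1+e^{-H}\beta^{-m}\big)\le2e^{128\varepsilon^2\beta n}.$$
Both $\varepsilon^2\beta n$ and $\kappa^2n$ are $O(b/K)$. Together with (9), this bounds the right side of hypothesis 2 by $O(b/K+\ln b)$. That is at most $b\ln2$ when $K$ is large. $\blacksquare$

### 7.3 Instantiation to General Codes

For a general code, we choose a center and a set of codewords that maximize a combination of agreement and entropy. As in [AJQST20], the property we need holds because its failure would improve the objective.

**Lemma 7.2 (Concentration).** *There are $M\subseteq M_0$ with $\ln|M|\ge H/2$, a set $I\subseteq[n]$ with $|I|\ge n/2$, and a vector $\mu\in\mathbb R^n$ with $|\mu_i|\le24\varepsilon$ on $I$, satisfying the following. For every $g\in[-2,2]^n$ supported on $I$ and every $s\in[0,1/2]$,*
$$\Pr_{x\in M}\big[\langle g,c_x-\mu\rangle\ge48\varepsilon ns\big]\le e^{-Hs^2}.$$

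*Proof.* Among all $y\in[-1,1]^n$ and $M\subseteq M_0$ with $|M|>4e^D$, choose a pair maximizing
$$\Phi(M,y)=\min_{x\in M}\langle y,c_x\rangle-24\varepsilon\|y\|_2^2+\frac{6\varepsilon n}H\ln|M| .$$
The first term is less than $3\varepsilon n$. Otherwise, round $y$ independently to a sign vector with mean $y$. By (7), its expected list size would exceed $2e^D$.

Since $\Phi(M,y)\ge\Phi(M_0,0)=6\varepsilon n$, it follows that $\ln|M|\ge H/2$ and $\|y\|_2^2\le n/8$. Set $I=\{i:|y_i|\le1/2\}$ and $\mu=48\varepsilon y$. Then $|I|\ge n/2$.

Let $M'$ be the set of $x\in M$ satisfying the event in the lemma. If $|M'|\le4e^D$, then
$$|M'|/|M|\le4e^{D-H/2}\le e^{-H/4}\le e^{-Hs^2}.$$
Otherwise $(M',y+(s/4)g)$ is feasible. Moving to this pair increases the sum of the first two terms of $\Phi$ by at least
$$\frac s4\min_{x\in M'}\langle g,c_x-\mu\rangle-24\varepsilon\Big(\frac s4\Big)^2\|g\|_2^2\ \ge\ 12\varepsilon ns^2-6\varepsilon ns^2=6\varepsilon ns^2 .$$
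By maximality, the third term falls by at least as much. Hence $\ln(|M|/|M'|)\ge Hs^2$. $\blacksquare$

*Proof of Theorem 7.1(i).* Take $M$, $I$ and $\mu$ from Lemma 7.2. Let $d_x$ equal $c_x-\mu$ on $I$ and zero elsewhere. Set $\lambda=2$ and $b=\lfloor H/(32\ell)\rfloor$. Since $H\ge K\ell^2$, we have $b=\Omega(K\ell)$ and $H=O(b^2)$.

For hypothesis 1, note that $\langle d_x,c_x\rangle\ge(1-24\varepsilon)n/2$. Apply Lemma 7.2 with $s=1/2$ and $g$ equal to $-c_x$ on $I$. It gives $\langle d_{x'},c_x\rangle\ge-24\varepsilon n$, except with probability $e^{-H/4}$. The same holds with $x$ and $x'$ exchanged. By (8), a pair fails to be confusable with probability at most
$$e^{-H/2}+2e^{-H/4}\le e^{-2b}.$$

For hypothesis 2, put $V=3072\,\varepsilon^3n$, so that $V\le H$ for large $K$. Lemma 7.2 with $g=\pm d_x$ gives $\Pr[|u|\ge Vs]\le2e^{-Hs^2}$ for $s\in[0,1/2]$. Therefore
$$\mathbb E\big[e^{2|u|}\mathbf 1_{|u|\le V/2}\big]\le1+\int_0^{1/2}4Ve^{2Vs-Hs^2}\,ds\le1+2Ve^{V^2/H}.$$
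All pairs have $2|u|\le512\varepsilon^2n$. So for $m\le4b$,
$$\frac{(2|u|)^m}{m!}\le\varepsilon^{-m}e^{512\varepsilon^3n}\le e^{H/8}\cdot e^{H/8}.$$
The pairs with $|u|>V/2$ have probability at most $2e^{-H/4}$, so they contribute at most $2$. Thus
$$\Psi_{2,4b}\le3+2Ve^{V^2/H}.$$

The assumption $H\ge K\varepsilon^3\sqrt\ell\,n$ gives $V^2/H=O(H/(K^2\ell))=O(b/K^2)$. It also gives $\kappa^2n=O(b/K)$. Together with (9), this bounds the right side of hypothesis 2 by $O(b/K+\ln b)$. That is at most $b\ln2$ when $K$ is large. $\blacksquare$

### 7.4 Tightness of the Exponent

The matching construction is standard concatenation, as in [GR08]. We use the following result. In list recovery, the decoder queries a set of candidate symbols at each position, and an error is a position whose set misses the correct symbol.

**Theorem 7.3 ([HRW17]; see also [KRSW18]).** *Fix $R,\alpha>0$ with $R+\alpha<1$, and fix an input list size. There is an infinite family of codes of rate at least $R$, over an alphabet of constant size, that are locally list recoverable from a fraction $\alpha$ of errors with $O(n^{0.01})$ queries and constant output list size.*

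Fix $\varepsilon$. Take $R=\varepsilon/2$, $\alpha=1-\varepsilon$ and input lists of size $O(1/\varepsilon^2)$. Encode each symbol with a random binary code of rate $\Omega(\varepsilon^2)$, chosen to have lists of this size at radius $1/2-\varepsilon/2$. Restricting each message symbol to a subset whose size is a power of two makes the messages binary and loses at most a factor $2$ in rate.

A word that is $(1/2-\varepsilon)$-close to a codeword is $(1/2-\varepsilon/2)$-close to it on at least an $\varepsilon$ fraction of the inner blocks. Each outer query can therefore be answered by list decoding one block. This gives rate $\Omega(\varepsilon^3)$ with $Q=O_\varepsilon(n^{0.01})$ and $L=O_\varepsilon(1)$. Running each local algorithm $O(\log n)$ times at every position gives a list decoder, in the sense of Definition 2.2, with $T\le n^{1.02}$ and $S\le n^{0.02}$ for large $n$.

## A An Auxiliary Fact of Probability

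**Fact A.1 (Binomial Lower Bound).** *For $0<r\le1/2$ and integers $1\le j\le N/2$,*
$$\ln\Pr[\mathrm{Bin}(N,r)=j]\ \ge\ j\ln\frac{Nr}j+j-Nr-\frac{2j^2}N-Nr^2-\ln(e\sqrt j).$$

*Proof.* Combine the three inequalities
$$\binom Nj\ge\frac{N^j(1-j/N)^j}{j!}\ge\frac{N^je^{-2j^2/N}}{j!},\qquad j!\le e\sqrt j\,(j/e)^j,\qquad(1-r)^{N-j}\ge e^{-Nr-Nr^2}.\qquad\blacksquare$$
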